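\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,width=150mm,top=25mm,bottom=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\alph*),itemsep=1pt,topsep=3pt}

\newcommand{\cU}{\mathcal U}\newcommand{\cV}{\mathcal V}
\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}\newcommand{\e}{\mathrm e}
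\newcommand{\eps}{\varepsilon}\newcommand{\tO}{\widetilde O}
\newcommand{\FPRAS}{\mathsf{FPRAS}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Var}{\mathbf{Var}}
\DeclareMathOperator{\Cov}{\mathbf{Cov}}
\DeclareMathOperator{\poly}{poly}

\title{The Query Complexity of Counting Common Bases of Two Matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a fully polynomial-time randomized approximation scheme ($\FPRAS$) that counts the common bases of two matroids on $n$ elements to relative error $\eps$ with $\tO(n^{5/2}+n^2/\eps^2)$ rank queries. We also prove that $\widetilde\Omega(n^2/\eps^2)$ rank queries are necessary. This settles the rank-query complexity, up to polylogarithmic factors, for $\eps\le n^{-1/4}$. With independence oracles, a variant runs in total time $\tO(n^4+n^3/\eps^2)$. The recent algorithm of Chen and Liu has running time $\tO(n^{13}/\eps^2)$.

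We work with the soft intersection of Chen and Liu, and use all strengths of its penalty instead of a single one. The main ingredients are the following.
\begin{itemize}[leftmargin=1.5em,itemsep=2pt,topsep=3pt]
\item A Bochner inequality with an extra term. This term controls the covariances of the violated constraints, and the time needed to estimate their probabilities.
\item An accelerated method for finding external fields. It uses stochastic gradients when the penalty is strong, and batches of cutting planes when the penalty is weak.
\item A reduction from Gap-Hamming, which gives the lower bound.
\end{itemize}
\end{abstract}

\section{Introduction}

Let $\cM,\cN$ be matroids on a ground set $\cU$ of size $n$. Their common bases model bipartite perfect matchings, arborescences, strong orientations and many other objects. Algorithms for general matroids are usually compared by their number of oracle queries. An \emph{independence query} asks whether a set is independent, and a \emph{rank query} returns the rank of a set. One common basis can be found with $\tO(n^{3/2})$ rank queries \cite{CLSSW19}, or with $\tO(n^{7/4})$ independence queries \cite{Bli21}.

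Approximate counting was shown to be tractable only recently, by Chen and Liu \cite{CL26} and concurrently by OpenAI \cite{OAI26}. Chen and Liu state the running time $\tO(n^{13}/\eps^2)$. Their theorem for homogeneous measures, applied directly, gives $\tO(n^{12}/\eps^2)$, and we know of no smaller bound. In this paper we ask how many queries the problem really needs.

\begin{definition}[$\FPRAS$]
An $\FPRAS$ for $Z\ge0$ takes an instance and $\eps\in(0,1]$, runs in time polynomial in the instance size and $1/\eps$, and outputs a number in $[(1-\eps)Z,(1+\eps)Z]$ with probability at least $3/4$.
\end{definition}

We charge unit cost for an oracle call, for a uniform random real, and for an arithmetic operation, including $\exp$ and $\log$. The notations $\tO$ and $\widetilde\Omega$ hide powers of $\log(2n/\eps)$.

\begin{theorem}[Counting Common Bases]\label{thm:main}
The number of common bases of two matroids on $n$ elements has
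\begin{enumerate}
\item an $\FPRAS$ that makes $\tO(n^{5/2}+n^2/\eps^2)$ rank queries, or alternatively $\tO(n^{7/2}+n^3/\eps^2)$ independence queries;
\item an $\FPRAS$ that uses independence queries and has total running time $\tO(n^4+n^3/\eps^2)$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Query Lower Bound]\label{thm:lower}
Let $n$ be sufficiently large and $2^{-n/4}\le\eps\le1/2$. Suppose a randomized algorithm estimates the number of common bases of any two matroids on $n$ elements to relative error $\eps$ with probability at least $3/4$. Then in the worst case it makes
\[
\Omega\left(\frac{n^2}{\eps^2\log^5(n/\eps)}\right)
\]
rank queries, even if its computation is unrestricted.
\end{theorem}

The rank-query complexity is thus $\widetilde\Theta(n^2/\eps^2)$ for $2^{-n/4}\le\eps\le n^{-1/4}$. A rank query answers an independence query, so the lower bound holds for both oracles. In both models, even constant-factor counting is polynomially harder than finding a common basis.

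\begin{remark}
The natural target is $\widetilde\Theta(n^2/\eps^2)$ for every $\eps$, and we do not reach it. For constant $\eps$ our rank-query bounds differ by a factor $\sqrt n$. For independence queries they differ by a further factor $n$. The computation between queries in Theorem~\ref{thm:main}(a) is polynomial, but we have not optimized it.
\end{remark}

\subsection{Subset Convolution of Log-Concave Measures}

A nonzero weight function $\mu:\binom{\cU}{r}\to\R_{\ge0}$ is \emph{log-concave} if the polynomial $\sum_S\mu(S)\prod_{u\in S}z_u$ is log-concave on the positive orthant. Its \emph{dual} is $\mu^*(S)\coloneqq\mu(\cU\setminus S)$. Its \emph{coefficient range} $\cR_\mu$ is the ratio of its largest and smallest positive values. Given $\mu$ on $\binom{\cU}{r}$ and $\nu$ on $\binom{\cU}{n-r}$, we want to estimate
\[
Z\coloneqq\sum_{S}\mu(S)\,\nu(\cU\setminus S).
\]
An \emph{exchange step} takes $\omega\in\{\mu,\nu,\mu^*,\nu^*\}$, a set $Y$ that is one element short of a set in the support of $\omega$, and positive weights $z_v$. It returns $v\notin Y$ with probability proportional to $z_v\,\omega(Y+v)$. It can be carried out with $n$ evaluations of $\omega$.

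\begin{theorem}[Subset Convolution]\label{thm:conv}
Suppose that $\mu,\nu,\mu^*,\nu^*$ are log-concave. Suppose we are given a set in the support of each of $\mu,\nu$, together with its weight, and a bound $\cR_\mu\cR_\nu\le n^{O(n)}$. Then $Z$ has
\begin{enumerate}
\item an $\FPRAS$ that accesses $\mu,\nu$ through $\tO(n^{5/2}+n^2/\eps^2)$ exchange steps;
\item an $\FPRAS$ that uses $\tO(n^3+n^2/\eps^2)$ exchange steps and $\tO(n^4+n^3/\eps^2)$ other operations.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Find a basis of each matroid greedily, and return zero if their sizes differ. Let $\mu,\nu$ be the indicators of the bases of $\cM$ and of the dual matroid $\cN^*$. All four measures are indicators of the bases of a matroid, so they are log-concave \cite{AOV18,BH20}. Each evaluation takes one independence query.

With a rank oracle, an exchange step takes $O(\log n)$ queries. Give each $v\notin Y$ an independent exponential clock of rate $z_v$, and sort the elements by their clocks. Use binary search, as in \cite{CLSSW19}, to find the shortest prefix whose union with $Y$ has full rank. The last element of this prefix is the earliest $v$ for which $Y+v$ is a basis, so it has the required law. One rank query also gives a rank in the dual matroid. Now apply Theorem~\ref{thm:conv}.
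\end{proof}

Theorem~\ref{thm:conv} also covers common bases with polynomially bounded element weights. It covers homogeneous strongly Rayleigh measures \cite{BBL09}, such as determinantal ones, under the stated range bound. The slower convolution theorem of \cite{CL26} is more general, since it needs no hypothesis on the duals.

\subsection{Prior Work}

\paragraph{Counting bases and matchings.}
Jerrum, Sinclair and Vigoda \cite{JSV04} gave an $\FPRAS$ for the permanent. Anari, Liu, Oveis Gharan and Vinzant \cite{ALOV19} gave one for the bases of a single matroid. For two matroids, the soft intersection, its exchange chain, and the convex program for the external fields all come from \cite{CL26}.

The permanent of an $n\times n$ matrix can now be approximated in time $\tO(n^3/\eps^2)$, by work of Chen, Guo, Vigoda and Yang \cite{CGVY26} building on \cite{CVY26}. Two of our steps have counterparts in that work. They generate warm starts by annealing a relaxed constraint, as we do in Lemma~\ref{lem:fresh}. They also bound the variance of occupation times more sharply than the spectral gap allows, as we do in Proposition~\ref{prop:cov}(b). Their occupation bounds use flows on matchings, whereas ours comes from a Bochner inequality.

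\paragraph{Bochner-type methods.}
Chen and Liu obtained their spectral gap from an integrated Bochner identity, following \cite{Goe26}. The method is applied to down-up walks in \cite{CL26b} and to assignments in \cite{CGVY26}. Theorem~\ref{thm:bochner} is a version of the computation in \cite{CL26} that keeps one nonnegative term instead of discarding it. The new point is the use we make of this term.

\paragraph{Optimization and annealing.}
Our search for fields follows the linear coupling of Allen-Zhu and Orecchia \cite{AO17}, including their separate treatment of large gradient coordinates \cite{AO19}. See \cite{Lan12} for acceleration with noisy gradients. For weak penalties we replace the mirror step by a center-of-gravity step \cite{BV04}. Our final estimator is a form of thermodynamic integration. For related annealing schemes, and for the treatment of weakly dependent samples, see \cite{LV06,SVV09}.

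\paragraph{Lower bounds.}
Communication complexity has been used for query lower bounds on finding a common basis \cite{Har08,BMNT23}. For counting, deterministic algorithms cannot give good approximations even for one matroid \cite{ABF94}. We know of no earlier superlinear lower bound for randomized counting of common bases.

\section{Technical Overview}

\subsection{The Soft Intersection}\label{sec:soft}

Let $\cV\coloneqq\cU\times\{1,2\}$ and $\cV_u\coloneqq\{u\}\times\{1,2\}$. A \emph{state} is a pair $X=(S,T)$ with $w(X)\coloneqq\mu(S)\nu(T)>0$, viewed as an $n$-element subset of $\cV$. We call $u$ \emph{doubled} if $u\in S\cap T$, and a \emph{hole} if $u\notin S\cup T$. Let $A_u$ and $B_u$ be the indicators of these two kinds of \emph{defect}, and put
\[
G\coloneqq A-B\in\{-1,0,1\}^{\cU},\qquad D\coloneqq\sum_uA_u=\sum_uB_u.
\]
For a penalty $t\in(0,1]$ and a field $y\in\R^{\cU}$, define
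\[
\Phi(t,y)\coloneqq\log\sum_Xw(X)\,t^{D(X)}\e^{\ip y{G(X)}},\qquad
\pi_{t,y}(X)\coloneqq w(X)\,t^{D(X)}\e^{\ip y{G(X)}-\Phi(t,y)}.
\]
The function $\Phi$ is jointly convex in $(\log t,y)$ and nondecreasing in $t$. Write $a\coloneqq\E A$ and $b\coloneqq\E B$ for the expectations under $\pi_{t,y}$. Then $\partial_{\log t}\Phi=\E D$ and $\nabla_y\Phi=g\coloneqq a-b$.

We assume $Z>0$ until the end of Section~\ref{sec:conv}. The states with $D=0$ have total weight $Z$ for all $t$ and $y$. We define the \emph{surplus}
\[
\Gamma(t,y)\coloneqq\Phi(t,y)-\log Z=-\log\pi_{t,y}(D=0)\ge0.
\]

The \emph{exchange chain} runs in continuous time. Each $e\in X$ is removed at rate $1/t$ if it is a copy of a doubled element, and at rate $1$ otherwise. It is replaced at once by $e'=(v,i)$, possibly equal to $e$, with probability proportional to $\e^{y_v}w(X-e+e')$. Each replacement is one exchange step, and the total rate is at most $n+2D/t$.

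Complementing $X$ in $\cV$ replaces $(\mu,\nu,y)$ by $(\mu^*,\nu^*,-y)$, swaps $A$ with $B$, and preserves $D$. The exchange chain of the complement therefore gives a second chain with stationary law $\pi_{t,y}$. We call it the \emph{dual chain}.

\subsection{Counting Across Scales}

The rest of this section is informal. Write $t=(k/n)^2$. Chen and Liu showed that the exchange chain has spectral gap at least $1$, and that $a_ub_u\le4t$. When $a=b$, there are thus $O(k)$ defects on average, and a unit of time costs $O(n^2/k)$ steps.

We use all the scales $k=n,n/2,n/4,\dots,1$. Suppose that at each scale we know a field of surplus $\tO(k)$. Then the change in $\Phi$ between consecutive scales can be estimated within $\eps$ in $\tO(k/\eps^2)$ units of time. The two factors of $k$ cancel, and each scale costs $\tO(n^2/\eps^2)$ steps.

\subsection{Finding the Fields}

At scale $k$ we must halve a surplus of size $\tO(k)$. We do so in $\tO(k)$ rounds of an accelerated method. Each round needs samples that are independent of the earlier rounds, and producing one costs as much as $\tO(\sqrt n)$ units of time. A round then runs the chain for $\tO(k)$ units if it estimates the gradient, or for $\tO(n/k)$ units if it uses the visited states as cutting planes. Since $\min\{k,n/k\}\le\sqrt n$, each scale costs $\tO(k\cdot\sqrt n\cdot n^2/k)=\tO(n^{5/2})$ steps.

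\section{Preliminaries}

We assume $n\ge2$, and write $X+e$ and $X-e$ for adding and removing an element. For vectors, $\|\cdot\|$ is the Euclidean norm. For functions of the state, $\|\cdot\|_\pi$ and $\ip\cdot\cdot_\pi$ refer to $L^2(\pi)$.

\subsection{Log-Concave Measures}

The measure $w$ is log-concave on $\binom{\cV}{n}$. It remains so when each element of $\cV$ is given a positive multiplicative weight.

\begin{fact}[\cite{ALOV19,BH20,CGM21}]\label{fact:lc}
Let $w$ be log-concave on $\binom{\cV}{n}$.
\begin{enumerate}
\item Its support is the set of bases of a matroid, so it is connected by single exchanges.
\item For $|I|=n-2$, the matrix $(w(I+e+e'))_{e,e'\notin I}$, with zero diagonal, has at most one positive eigenvalue.
\item Let $\pi\propto w$, and let $\pi_{\min}$ be its least positive probability. The down-up walk removes a uniform element and adds one in proportion to $w$. From any state, it is within total variation distance $\eta$ of $\pi$ after $O(n\log(2+\log(1/\pi_{\min}))+n\log(1/\eta))$ steps.
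\end{enumerate}
\end{fact}

\subsection{Markov Chains}

\begin{fact}\label{fact:mc}
Let $P_m=\e^{-m\cL}$ be a finite reversible chain with stationary law $\pi$ and spectral gap at least $1$. Let $(X_\theta)_{\theta\ge0}$ be a stationary trajectory.
\begin{enumerate}
\item For a signed measure $\zeta$ of total mass $\zeta_0$, we have $\|\zeta P_m-\zeta_0\pi\|_1\le\e^{-m}\|\zeta/\pi\|_\pi$ and $\|\zeta P_m/\pi\|_\pi\le\|\zeta/\pi\|_\pi$.
\item If $\E_\pi\varphi=0$, then $\Var\bigl(\frac1m\int_0^m\varphi(X_\theta)\,d\theta\bigr)\le\frac2m\ip\varphi{\cL^{-1}\varphi}_\pi\le\frac2m\|\varphi\|_\pi^2$.
\item The states $X_0,X_1,\dots,X_m$ all avoid a given set of measure $p$ with probability at most $\e^{-pm/2}$.
\end{enumerate}
\end{fact}

Parts (a) and (b) follow from the spectral theorem. Part (c) is the expander-walk bound of \cite{AKS87}. Indeed, if $f$ vanishes on the set, then
\[
\ip f{P_1f}_\pi\le\e^{-1}\|f\|_\pi^2+(1-\e^{-1})(\E f)^2\le(1-p/2)\|f\|_\pi^2.
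\]

\subsection{Gaussians on Convex Sets}

\begin{fact}\label{fact:gauss}
Let $\gamma$ be the Gaussian measure with mean $y_0$ and covariance $R^2I$. For a convex body $K$, let $\gamma_K$ be $\gamma$ conditioned on $K$, and let $c_K$ be its mean.
\begin{enumerate}
\item Every halfspace containing $c_K$ has $\gamma_K$-measure at least $1/\e$.
\item If $K'\subseteq K$ is a convex body, then $\|c_{K'}-c_K\|^2\le2R^2\log(\gamma(K)/\gamma(K'))$.
\item Let $K\subseteq y_0+[-R,R]^{\cU}$ be an explicit polytope that contains a known cube of side $2$. Then $\log\gamma(K)$ and $c_K$ can be approximated to additive error $\delta$, with failure probability $\eta$, in time polynomial in $R$, $1/\delta$, $\log(1/\eta)$ and the size of the description of $K$.
\end{enumerate}
\end{fact}

Part (a) is Gr\"unbaum's inequality for log-concave densities \cite{LV07}. Part (c) follows from the sampling and integration algorithms of \cite{LV06}. For (b), every exponential tilt of $\gamma_K$ has covariance at most $R^2I$ \cite{BL76}. With Jensen's inequality on $K'$, this gives
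\[
\gamma_K(K')\,\e^{\ip v{c_{K'}-c_K}}\le\E_{h\sim\gamma_K}\e^{\ip v{h-c_K}}\le\e^{R^2\|v\|^2/2}.
\]
Take $v=(c_{K'}-c_K)/R^2$.

\section{Defect Statistics via a Refined Bochner Inequality}\label{sec:bochner}

For the first theorem we let each $u$ have its own penalty $t_u\in(0,1]$. Absorb the field into $w$, and put $\psi(Y)\coloneqq\prod_{u:\cV_u\subseteq Y}t_u$ for $Y\subseteq\cV$. Then $\pi=w\psi/W$ for a constant $W$, and $e\in X$ is removed at rate $\lambda_e(X)\coloneqq\psi(X-e)/\psi(X)$.

For a function $f$ of the state and $|Y|=n-1$, let $\bar f(Y)$ be the average of $f(Y+e)$ with weights $w(Y+e)$. Put $\xi_e(X)\coloneqq f(X)-\bar f(X-e)$. The Laplacian of the exchange chain is
\[
\cL=\sum_u\cL_u,\qquad(\cL_uf)(X)\coloneqq\sum_{e\in X\cap\cV_u}\lambda_e(X)\,\xi_e(X).
\]
Grouping terms by $Y=X-e$ gives
\begin{equation}\label{eq:form}
\ip\varphi{\cL f}_\pi=\frac1W\sum_{|Y|=n-1}\psi(Y)\sum_{e\notin Y}w(Y+e)\,\varphi(Y+e)\bigl(f(Y+e)-\bar f(Y)\bigr).
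\end{equation}
Each inner sum is a multiple of a covariance of $\varphi$ and $f$. Hence the chain is reversible, and $\ip f{\cL f}_\pi=\E\sum_{e\in X}\lambda_e\xi_e^2$. It is irreducible by Fact~\ref{fact:lc}(a).

\begin{theorem}[Refined Bochner Inequality]\label{thm:bochner}
For every function $f$,
\[
\|\cL f\|_\pi^2\ge\ip f{\cL f}_\pi+\sum_u(1-t_u)\,\E\bigl[A_u(\cL_uf)^2\bigr].
\]
\end{theorem}

The proof is in Section~\ref{sec:bochner-proof}. Dropping the last term recovers two results of Chen and Liu. We include their argument for the second.

\begin{corollary}[\cite{CL26}]\label{cor:CL}
The exchange chain has spectral gap at least $1$, and $a_ub_u\le4t_u$ for all $u$.
\end{corollary}

\begin{proof}
For the gap, apply the theorem to an eigenfunction. Next suppose $a_ub_u>0$, and put $\theta\coloneqq\sqrt{t_ub_u/a_u}$. Reset $t_u$ to $1$ and add $\log\theta$ to $y_u$. The new probabilities $q_0,q_1,q_2$ that $u$ lies in zero, one or two of the sets are proportional to $b_u$, $\theta(1-a_u-b_u)$ and $b_u$. In particular $q_0\le1/2$. A hole at $u$ can only be created from a single copy, and at rate at most $1$. The Poincar\'e inequality for $B_u$ thus gives $q_0(1-q_0)\le q_1$. Hence $b_u\le2\theta$, which is the claim.
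\end{proof}

From now on all penalties equal $t$. The extra term gives the following bounds.

\begin{proposition}\label{prop:cov}
Let $t<1$. For all $h\in\R^{\cU}$ and $u\in\cU$:
\begin{enumerate}
\item $\Var\ip hA\le\frac1{1-t}\sum_vh_v^2a_v$;
\item $\ip{A_u-a_u}{\cL^{-1}(A_u-a_u)}_\pi\le a_u(a_u+t)$.
\end{enumerate}
The same bounds hold for $B$ and $b$, with $\cL$ the Laplacian of the dual chain.
\end{proposition}

\begin{proof}
Take $\varphi=A_u$ in \eqref{eq:form}. The sets $Y\supseteq\cV_u$ contribute zero. For the other sets $Y$, only the terms with $e\in\cV_u$ can be nonzero. Therefore $\ip{A_u}{\cL f}_\pi=\E[A_u\cL_uf]$ for every $f$.

Now put $\varphi\coloneqq\ip h{A-a}$, $V\coloneqq\|\varphi\|_\pi^2$ and $V_0\coloneqq\sum_vh_v^2a_v$. We may assume $V>0$. For $f\coloneqq\cL^{-1}\varphi$, Cauchy--Schwarz gives
\[
V=\sum_vh_v\,\E[A_v\cL_vf]\le\sqrt{V_0}\,\Bigl(\sum_v\E\bigl[A_v(\cL_vf)^2\bigr]\Bigr)^{1/2}.
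\]
Since $\|\cL f\|_\pi^2=V$, Theorem~\ref{thm:bochner} yields
\[
0\le\ip\varphi{\cL^{-1}\varphi}_\pi\le V-(1-t)V^2/V_0.
\]
This proves (a). For (b), substitute $V=a_u(1-a_u)$ and $V_0=a_u$. The statements about holes follow by complementation.
\end{proof}

\subsection{Consequences for the Partition Function}

We measure the cost of a unit of time by
\[
\Lambda(t,y)\coloneqq n+\frac{1+\Gamma(t,y)}t.
\]

\begin{lemma}\label{lem:penalty}
For all $y$ and $0<t\le t'\le1$:
\begin{enumerate}
\item $\Var_{t,y}D\le n$ and $(1-t)\,\E_{t,y}D\le\Gamma(t,y)$;
\item the total rate of either chain at $(t',y)$ has $L^2(\pi_{t',y})$-norm $O(\Lambda(t,y))$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:cov}(a), $\partial_{\log t}\E D=\Var D\le\E D/(1-t)$. For $t\le1/2$ this is at most $n$, since $D\le n/2$. For $t\ge1/2$ the total rate is at most $2n$ and a step changes $D$ by at most $1$, so the Poincar\'e inequality gives $\Var D\le n$.

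The differential inequality also says that $(1-t)\E_{t,y}D/t$ is nonincreasing in $t$. Hence
\[
\Gamma(t,y)=\int_0^t\frac{\E_{\theta,y}D}{\theta}\,d\theta\ge(1-t)\,\E_{t,y}D.
\]
For (b), the case $t'\ge1/2$ is immediate. If $t'\le1/2$, the same monotonicity gives $\E_{t',y}D/t'\le2\Gamma(t,y)/t$. Moreover $\|D\|_\pi\le\E D+1$, because $\Var D\le2\E D$.
\end{proof}

When $t$ is fixed we omit it from $\Phi$, $\Gamma$ and $\pi$.

\begin{lemma}[Smoothness]\label{lem:smooth}
Let $t\le1/4$ and $\|v\|_\infty\le1/10$, and evaluate $a,b,g$ at the field $x$. Then
\[
\Phi(x+v)\le\Phi(x)+\ip gv+3\sum_uv_u^2(a_u+b_u),\qquad\Gamma(x+v)\le2\Gamma(x).
\]
\end{lemma}

\begin{proof}
At every field, Proposition~\ref{prop:cov}(a) and its dual give
\begin{equation}\label{eq:var}
\Var\ip h{A\pm B}\le4\sum_uh_u^2(a_u+b_u).
\end{equation}
Let $M(\theta)$ be the value of $\sum_uq_u(a_u+b_u)$ at $x+\theta v$, where either $q_u=v_u^2$ for all $u$ or $q_u=1$ for all $u$. Then $M'=\Cov(\ip q{A+B},\ip vG)$. In both cases Cauchy--Schwarz and \eqref{eq:var} give $|M'|\le4\|v\|_\infty M$. So $M(\theta)\le\e^{0.4}M(0)\le\frac32M(0)$ on $[0,1]$.

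With the first choice of $q$, the second derivative of $\Phi$ along the segment is at most $4M(\theta)\le6M(0)$. This proves the first bound. With the second choice, the gradient on the segment has $\ell_1$-norm at most $M(\theta)\le3\E_xD\le4\Gamma(x)$, by Lemma~\ref{lem:penalty}(a). This proves the second bound.
\end{proof}

The next lemma bounds how far we must move to reach a good field.

\begin{lemma}\label{lem:near}
Suppose $k\coloneqq n\sqrt t\ge1$ and $\Gamma(t,y_0)\le\Delta$, where $\Delta>0$. Then some $y^*$ satisfies $\|y^*-y_0\|_\infty\le2\Delta$ and $\Gamma(t,y^*)\le6k$.
\end{lemma}

\begin{proof}
For $\theta\le t$, let $\phi(\theta)$ be the minimum of $\Gamma(\theta,\cdot)$ over $y_0+[-2\Delta,2\Delta]^{\cU}$. At a minimizer $y$, the optimality conditions and convexity give
\[
2\Delta\|g\|_1=\ip g{y_0-y}\le\Gamma(\theta,y_0)\le\Delta.
\]
Corollary~\ref{cor:CL} gives $\min\{a_u,b_u\}\le2\sqrt\theta$. Hence, at the minimizer,
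\[
\E D=\sum_u\min\{a_u,b_u\}+\tfrac12\|g\|_1\le2n\sqrt\theta+\tfrac14.
\]
At $\theta_0\coloneqq1/(64n^2)$ this is at most $1/2$, so $\phi(\theta_0)\le\log2$. The function $\phi$ is convex in $\log\theta$. Wherever it is differentiable, its derivative in $\log\theta$ is $\E D$ at a minimizer. Integrating from $\theta_0$ to $t$ gives $\phi(t)\le\log2+4k+\frac14\log(64k^2)\le6k$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:bochner}}\label{sec:bochner-proof}

For distinct $e,e'\in X$, put $\lambda_{ee'}\coloneqq\psi(X-e-e')/\psi(X)$. We first show that
\begin{equation}\label{eq:cross}
\E\sum_{e\ne e'\in X}\lambda_{ee'}\,\xi_e\xi_{e'}\ge0,
\end{equation}
where the sum is over ordered pairs. Group the terms by $I=X-e-e'$, and fix one $I$. Draw $(e,e')$ with probability proportional to $w(I+e+e')$, and let $F\coloneqq f(I+e+e')$. We may subtract a constant from $f$ so that $\E F=0$. Put $\phi\coloneqq\E[F\mid e]$ and $\phi'\coloneqq\E[F\mid e']$. The contribution of $I$ is a nonnegative multiple of
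\[
\E\bigl[(F-\phi)(F-\phi')\bigr]=\E\bigl[(F-\phi-\phi')^2\bigr]-\E[\phi\phi'].
\]
The quadratic form of the matrix in Fact~\ref{fact:lc}(b) is positive on the all-ones vector. The vector $(\bar f(I+e))_e$ is orthogonal to the all-ones vector in this form, since $\E\phi=0$. There is only one positive eigenvalue, so $\E[\phi\phi']\le0$. This proves \eqref{eq:cross}.

Now subtract the left side of \eqref{eq:cross} from $\|\cL f\|_\pi^2=\E\sum_{e,e'}\lambda_e\lambda_{e'}\xi_e\xi_{e'}$. If $e,e'$ are copies of different elements, then $\lambda_{ee'}=\lambda_e\lambda_{e'}$ and their terms cancel. An element with a single copy $e$ contributes $\xi_e^2=\lambda_e\xi_e^2$. A doubled element $u$, with copies $e,e'$, has $\lambda_e=\lambda_{e'}=\lambda_{ee'}=1/t_u$. It contributes
\[
\frac{(\xi_e+\xi_{e'})^2}{t_u^2}-\frac{2\xi_e\xi_{e'}}{t_u}=\lambda_e\xi_e^2+\lambda_{e'}\xi_{e'}^2+(1-t_u)(\cL_uf)^2.
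\]
Summing over $u$ and taking expectations proves the theorem. \qed

\section{The Subset Convolution Algorithm}\label{sec:conv}

We now prove Theorem~\ref{thm:conv}. Put $L\coloneqq C\log(2n/\eps)$ for a sufficiently large constant $C$. In particular $\log(4^n\cR_\mu\cR_\nu)\le nL^2/2$. All penalties below are at least $t_*\coloneqq(100n)^{-2}$, and all fields have entries of size $\poly(n,L)$.

A quantity is \emph{negligible} if it is at most $\e^{-\Omega(L)}\poly(n,L,1/\eps)$, with implied constants independent of $C$. We ignore events of negligible probability. Formally, we couple the algorithm with an ideal run. In that run, samples have exactly their intended laws, a failed estimate in Lemma~\ref{lem:heavy} is replaced by the true value, and any other negligible event stops the run. Expected costs refer to the ideal run, and become worst-case bounds in Section~\ref{sec:wrap}.

\subsection{Fresh Samples}

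Say that $\pi$ is \emph{close} to $\pi'$ if $\|\pi/\pi'\|_{\pi'}^2\le\e$. We can then \emph{transfer} a sample of $\pi$ to $\pi'$ by running the exchange chain of $\pi'$ for time $L$. By Fact~\ref{fact:mc}(a), the error is negligible. By the same fact and Cauchy--Schwarz, the expected number of steps is $O(L)$ times the $L^2(\pi')$-norm of the total rate.

For an exponential family $\pi_\theta\propto\pi_0\e^{\theta F}$ with log-partition function $\phi$,
\begin{equation}\label{eq:chi}
\log\|\pi_\theta/\pi_{\theta'}\|_{\pi_{\theta'}}^2=\phi(2\theta-\theta')-2\phi(\theta)+\phi(\theta').
\end{equation}

\begin{lemma}\label{lem:fresh}
Using new randomness, we can generate a stationary trajectory of length $m$ of either chain at $(t,y)$, up to negligible error. The expected number of exchange steps is $\tO((\sqrt n+m)\Lambda(t,y))$.
\end{lemma}

\begin{proof}
Sample from $\pi_{1,y}$ in $\tO(n)$ steps by Fact~\ref{fact:lc}(c). Then lower $\theta$, the logarithm of the penalty, from $0$ to $\log t$, transferring the sample each time. Use a first decrement of $1/n$ and later decrements of $\min\{|\theta|,n^{-1/2}\}$, shortening the last one if necessary.

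The first pair of laws is close because $D\le n/2$. For the later pairs we have $2\theta-\theta'\le0$, so closeness follows from \eqref{eq:chi} and $\Var D\le n$. There are $\tO(\sqrt n)$ transfers. Finally, run the required chain for time $m$. Lemma~\ref{lem:penalty}(b) bounds all the costs.
\end{proof}

\subsection{Choosing External Fields}

Throughout this subsection $t\le1/4$ is fixed, $s\coloneqq\sqrt t$, and $k\coloneqq ns$.

\begin{proposition}\label{prop:fields}
Suppose $k\ge1$, put $\Delta\coloneqq L^2k$, and let $y_0$ satisfy $\Gamma(y_0)\le\Delta$. There are two procedures that return $y$ with $\|y-y_0\|_\infty=O(\Delta)$, such that $\Gamma(y)\le\Delta/2$ with probability at least $1-20/L^2$.
\begin{enumerate}
\item The first uses $\tO(n^{5/2}+n^2k)$ exchange steps in expectation, and $\tO(n)$ operations per step.
\item The second uses $\tO(n^{5/2}+n^3/k)$ exchange steps in expectation, and polynomial additional time.
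\end{enumerate}
\end{proposition}

Both procedures treat the coordinates with many defects separately. Given estimates $\hat a,\hat b$ at a field $x$, call $u$ \emph{heavy} if $\max\{\hat a_u,\hat b_u\}\ge10s$, and \emph{light} otherwise. Define
\[
d_u\coloneqq\tfrac1{20}\bigl(\mathbf 1[\hat b_u\ge10s]-\mathbf 1[\hat a_u\ge10s]\bigr),\qquad H\coloneqq\sum_{u\text{ heavy}}(a_u+b_u).
\]

\begin{lemma}\label{lem:heavy}
From $O(L)$ fresh trajectories of constant length at $x$, we obtain estimates with $|\hat a_u-a_u|\le(a_u+t)/10$ and $|\hat b_u-b_u|\le(b_u+t)/10$ for all $u$, except with negligible probability. Given such estimates, $a_u+b_u\le23s$ for every light $u$, and hence $2\E D\le23k+H$. Moreover, if $\|v\|_\infty\le1/100$, then
\begin{equation}\label{eq:descent}
\Phi(x+v+d)+\tfrac12\Var\ip vG\le\Phi(x)+\ip gv+115s\|v\|^2-H/30.
\end{equation}
All expectations and variances here are under $\pi_x$.
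\end{lemma}

\begin{proof}
Average $A_u$ over a trajectory of length $1000$. By Fact~\ref{fact:mc}(b), Proposition~\ref{prop:cov}(b) and Chebyshev's inequality, the average has the required accuracy with probability at least $4/5$. Take the median of $O(L)$ independent averages. Use the dual chain for $B_u$.

Since $t\le s/2$, a light coordinate has $a_u,b_u\le11.2s$. If $\hat a_u\ge10s$, then $a_u\ge9s$, and Corollary~\ref{cor:CL} gives $b_u\le4s/9\le a_u/20$. In that case $d_u=-1/20$ and $g_u\ge0.9(a_u+b_u)$. The case $\hat b_u\ge10s$ is symmetric. Hence $\ip gd\le-0.045H$. Lemma~\ref{lem:smooth} and \eqref{eq:var} give
\begin{align*}
\Phi(x+v+d)&\le\Phi(x)+\ip gv-0.045H+3\bigl(23s\|v\|^2+0.06^2H\bigr),\\
\tfrac12\Var\ip vG&\le2\bigl(23s\|v\|^2+10^{-4}H\bigr).
\end{align*}
Adding these proves \eqref{eq:descent}.
\end{proof}

\paragraph{The common iteration.}
Put $R\coloneqq3\Delta$, $\tau\coloneqq1/(200R)$ and $K_0\coloneqq y_0+[-R,R]^{\cU}$. Fix $y^*$ as in Lemma~\ref{lem:near}, so that $y^*+[-1,1]^{\cU}\subseteq K_0$. Both procedures keep a field $y$ and a \emph{center} $c\in K_0$, initially equal to $y_0$. A round queries a point $x$, computes $d$ at $x$, selects a new center $c'\in K_0$, and proposes a new field $y'$, where
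\[
x\coloneqq\frac{y+\tau c}{1+\tau},\qquad y'\coloneqq x+\tau(c'-c)+d.
\]
By induction $\|y-y_0\|_\infty\le14R$. Indeed, this bound gives $\|x-y_0\|_\infty\le14R-13\tau R/(1+\tau)\le14R-0.06$, while $\|y'-x\|_\infty\le0.06$. It follows that $\|x-y\|_\infty\le15\tau R\le1/10$. By Lemma~\ref{lem:smooth},
\begin{equation}\label{eq:compare}
\Gamma(y)/2\le\Gamma(x)\le2\Gamma(y).
\end{equation}

\begin{lemma}\label{lem:round}
Let $\cG$ be a set of states with $\pi_x(\cG)\ge1-\rho$, where $0\le\rho\le1/2$. Then
\[
\Phi(y')\le\Phi(y)+\tau\,\E_x\bigl[\ip G{c'-x}\bigm|\cG\bigr]+3\rho+115s\tau^2\|c'-c\|^2-H/30.
\]
\end{lemma}

\begin{proof}
We have $y-x=-\tau(c-x)$. Restricting to $\cG$ and applying Jensen's inequality gives
\[
\Phi(y)-\Phi(x)=\log\E_x\e^{\ip G{y-x}}\ge-2\rho-\tau\,\E_x\bigl[\ip G{c-x}\bigm|\cG\bigr].
\]
Let $v\coloneqq\tau(c'-c)$, so $\|v\|_\infty\le1/100$. By Cauchy--Schwarz,
\[
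\ip gv-\E_x\bigl[\ip Gv\bigm|\cG\bigr]\le\sqrt{2\rho\Var\ip vG}\le\rho+\tfrac12\Var\ip vG.
\]
Combine these two bounds with \eqref{eq:descent}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fields}(a)]
Put $m\coloneqq1/\tau$ and $\beta\coloneqq1/(460s\tau)$. In each round, after finding the heavy coordinates, generate one fresh trajectory of length $m$ of each chain at $x$. For light $u$, let $\hat g_u$ be the time average of $A_u$ in the exchange chain minus that of $B_u$ in the dual chain. For heavy $u$, set $\hat g_u\coloneqq0$. Let $c'$ be the Euclidean projection of $c-\beta\hat g$ onto $K_0$, and replace $(y,c)$ by $(y',c')$. After $N\coloneqq\lceil\Delta/(k\tau)\rceil$ rounds, return the average of the query points $x_1,\dots,x_N$.

Consider one round, conditioned on the past and on the heavy set. Let $g^\circ$ be $g$ with its heavy coordinates set to zero. Then $\E\hat g=g^\circ$. Light coordinates have $a_u,b_u\le12s$, so Fact~\ref{fact:mc}(b) and Proposition~\ref{prop:cov}(b) give
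\[
\E\|\hat g-g^\circ\|^2\le624ns^2/m=624ks\tau.
\]
We split $\ip g{c'-x}$ into five terms. The first four satisfy
\begin{align*}
\ip g{y^*-x}&\le6k-\Gamma(x),\\
\ip{g-g^\circ}{c'-y^*}&\le2RH,\\
\ip{\hat g}{c'-y^*}&\le\tfrac1{2\beta}\bigl(\|c-y^*\|^2-\|c'-y^*\|^2-\|c'-c\|^2\bigr),\\
\ip{g^\circ-\hat g}{c'-c}&\le\beta\|\hat g-g^\circ\|^2+\tfrac1{4\beta}\|c'-c\|^2.
\end{align*}
The first line is convexity, and the third is the optimality condition for the projection. The fifth term, $\ip{g^\circ-\hat g}{c-y^*}$, has mean zero.

Apply Lemma~\ref{lem:round} with $\rho=0$. The terms in $\|c'-c\|^2$ cancel because $\tau/(4\beta)=115s\tau^2$. The terms in $H$ have nonpositive sum because $2\tau R=1/100$. Also $624ks\tau\beta\le2k$. Hence
\[
\E\Bigl[\Gamma(y')+\tfrac\tau{2\beta}\|c'-y^*\|^2\Bigr]\le\Gamma(y)+\tfrac\tau{2\beta}\|c-y^*\|^2+\tau\bigl(8k-\Gamma(x)\bigr).
\]
Initially $\frac\tau{2\beta}\|c-y^*\|^2\le230s\tau^2nR^2\le k$. Summing over the rounds gives
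\[
\frac1N\sum_{i=1}^N\E\,\Gamma(x_i)\le8k+\frac{\Delta+k}{\tau N}\le10k.
\]
By convexity and Markov's inequality, the output has surplus above $\Delta/2$ with probability at most $20/L^2$. The same display bounds the average of $\E\Lambda(t,x_i)$ by $O(n^2/k)$. Since $N$ and $m$ are $\tO(k)$, Lemma~\ref{lem:fresh} gives expected cost $\tO(k(\sqrt n+k)n^2/k)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fields}(b)]
Let $\gamma$ be as in Fact~\ref{fact:gauss}. We keep a polytope $K$, initially $K_0$, and take $c=c_K$. Say that a state $X$ \emph{rejects} $h\in\R^{\cU}$ in the current round if
\[
\ip{G(X)}{h-x}>L\,D(X)-\Delta/8.
\]
A round proceeds as follows.
\begin{enumerate}[label=(\arabic*)]
\item Compute $d$ at $x$. Generate a fresh trajectory at $x$ of length $m\coloneqq\lceil L/s\rceil$.
\item Let $K'$ be the set of $h\in K$ rejected by none of $X_0,X_1,\dots,X_m$. Test by linear programming whether $K'$ contains a translate of $[-1,1]^{\cU}$. If not, return $y$.
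\item Compute $c'\coloneqq c_{K'}$ and $\kappa\coloneqq\log(\gamma(K)/\gamma(K'))$. If $\kappa\le1/(200s)$, replace $y$ by $y'$ and call the round a \emph{move}. Otherwise keep $y$.
\item Replace $(K,c)$ by $(K',c')$.
\end{enumerate}
Return $y$ after $\lceil10^5\Delta\rceil$ rounds. We argue as if $c'$ and $\kappa$ were exact. Fact~\ref{fact:gauss}(c) supplies them to any inverse-polynomial accuracy, and such errors fit within the slack of the inequalities below.

\emph{Every move decreases $\Phi(y)$.} Call $h$ \emph{bad} if a sample from $\pi_x$ rejects it with probability at least $10^{-6}$. By Fact~\ref{fact:mc}(c), a fixed bad point lies in $K'$ with probability at most $\exp(-10^{-6}m/2)$. By Fubini's theorem and Markov's inequality, except with negligible probability,
\[
\gamma_K(\{h\in K':h\text{ is bad}\})\le10^{-6}\e^{-1/s}.
\]
In a move we have $\gamma_K(K')\ge\e^{-1/s}$, so the bad points have $\gamma_{K'}$-measure at most $10^{-6}$. Thus $X\sim\pi_x$ rejects an independent $h\sim\gamma_{K'}$ with probability at most $2\cdot10^{-6}$. By Fact~\ref{fact:gauss}(a), a state that rejects $c'$ rejects a set of $\gamma_{K'}$-measure at least $1/\e$. So the set $\cG$ of states that do not reject $c'$ has $\pi_x(\cG)\ge1-10^{-5}$.

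By the definition of $\cG$, Lemma~\ref{lem:heavy} and Fact~\ref{fact:gauss}(b),
\begin{gather*}
\E_x\bigl[\ip G{c'-x}\bigm|\cG\bigr]\le2L\,\E_xD-\Delta/8\le L(23k+H)-\Delta/8,\\
\|c'-c\|^2\le2R^2\kappa\le R^2/(100s).
\end{gather*}
We have $\tau\Delta=1/600$ and $\tau L\le1/30$. Lemma~\ref{lem:round} therefore gives
\[
\Phi(y')-\Phi(y)\le-\frac1{4800}+\frac{23}{600L}+3\cdot10^{-5}+3\cdot10^{-5}\le-10^{-4}.
\]
Consequently $\Gamma(y)$ never increases, and there are at most $10^4\Delta$ moves.

\emph{The output has small surplus.} Suppose that the output has surplus above $\Delta/2$. Then $\Gamma(x)>\Delta/4$ in every round, by monotonicity and \eqref{eq:compare}. There are at most $n^{2j}$ values of $G$ with $D=j$. So, except with probability $2\e^{-L}$, a sampled state $X$ satisfies
\[
\pi_x\bigl(G=G(X)\bigr)\ge\e^{-L}(2n^2)^{-D(X)}.
\]
We also have
\[
\e^{\Gamma(y^*)-\Gamma(x)}=\E_x\e^{\ip G{y^*-x}}\ge\pi_x\bigl(G=G(X)\bigr)\,\e^{\ip{G(X)}{y^*-x}}.
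\]
Since $\|G\|_1=2D$, every $h\in y^*+[-1,1]^{\cU}$ satisfies
\[
\ip{G(X)}{h-x}\le6k-\Delta/4+L+\bigl(\log(2n^2)+2\bigr)D(X)\le L\,D(X)-\Delta/8.
\]
This cube therefore stays in $K$, and the procedure does not return early.

The density of $\gamma$ varies by a factor at most $\e^{n/2}$ on $K_0$. Hence the sum of $\kappa$ over all rounds is at most $n(\log R+1/2)\le nL$. At most $200snL\le\Delta$ rounds are then not moves. This bounds the number of rounds by $(10^4+1)\Delta$, a contradiction.

\emph{Cost.} Every query has $\Gamma(x)\le2\Delta$, so $\Lambda(t,x)=\tO(n^2/k)$. There are $\tO(k)$ rounds and $m=\tO(n/k)$. Lemma~\ref{lem:fresh} gives expected cost $\tO(k(\sqrt n+n/k)n^2/k)$.
\end{proof}

\subsection{Integrating Along a Segment}

The next lemma needs only a bound on the oscillation of the log-partition function. It does not need a pointwise bound on the variance.

\begin{lemma}\label{lem:integrate}
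Let $\pi_\theta\propto\pi_0\e^{\theta F}$ have log-partition function $\phi$, where $|F|\le\poly(n,L)$. Suppose that $\phi$ varies by at most $\Delta$ on $[0,1]$, where $1\le\Delta\le\poly(n,L)$. Suppose also that for $\theta\in[0,1]$, the law $\pi_\theta$ has an exchange chain whose total rate has $L^2(\pi_\theta)$-norm $O(\Lambda)$. Let $1/\poly(n,L,1/\eps)\le\delta\le1$. Given a sample of $\pi_0$, we can estimate $\phi(1)-\phi(0)$ with mean-square error at most $\delta^2$, using $\tO(\Lambda\Delta/\delta^2)$ exchange steps in expectation.
\end{lemma}

\begin{proof}
Choose $2\le q=O(L)$ with $|F|\le2^q$. The points $2^{-i}$ and $1-2^{-i}$, for $1\le i\le q$, divide $[0,1]$ into $2q$ intervals. For each such interval $I$,
\begin{equation}\label{eq:slope}
|\phi'(\theta)|\le2\Delta/|I|\qquad\text{whenever }\theta\text{ is within }|I|/2\text{ of }I.
\end{equation}
For the two end intervals this follows from $|\phi'|\le2^q$. For the others it follows from convexity, which gives $|\phi'(\theta)|\le\Delta/\min\{\theta,1-\theta\}$.

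Divide each interval into $M\coloneqq\lceil32q\Delta/\delta^2\rceil$ equal cells. Let $\ell_i$ be the length of the $i$th cell, and choose $\theta_i$ uniformly and independently in it. If $\theta_i\in I$, then $|\theta_{i+1}-\theta_i|\le3|I|/M$. By \eqref{eq:slope}, the right side of \eqref{eq:chi} is at most $12\Delta/M\le1$ for this pair. The same holds for the pair $0,\theta_1$. We may thus transfer the sample successively to obtain $X_i\sim\pi_{\theta_i}$, within the stated cost. The estimate is $\sum_i\ell_iF(X_i)$, and its mean is $\phi(1)-\phi(0)$.

Condition on the $\theta_i$. For $i<j$, the signed measure $\zeta(X)\coloneqq\E[F(X_i)\mathbf 1[X_{j-1}=X]]$ is bounded in absolute value by $2^q\pi_{\theta_{j-1}}$. Fact~\ref{fact:mc}(a), applied to the $j$th transfer, shows that $\Cov(F(X_i),F(X_j))$ is negligible.

Let $\omega_i$ be the increase of $\phi'$ across the $i$th cell. By \eqref{eq:slope},
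\[
\sum_i\ell_i\omega_i\le2q\cdot\frac{4\Delta}M\le\frac{\delta^2}4.
\]
Up to a negligible term, the expected conditional variance of the estimate is $\sum_i\ell_i^2\,\E\phi''(\theta_i)=\sum_i\ell_i\omega_i$. The variance of its conditional mean is at most $\sum_i(\ell_i\omega_i)^2$. The total is at most $\delta^2$.
\end{proof}

\subsection{Wrapping Up}\label{sec:wrap}

\begin{proof}[Proof of Theorem~\ref{thm:conv}]
Put $J\coloneqq\lfloor\log_2n\rfloor$. For $j\ge0$, put $t_j\coloneqq4^{-j}$, $k_j\coloneqq n2^{-j}$ and $\Delta_j\coloneqq L^2k_j$.

\emph{Fields at all scales.} Start with $y_0\coloneqq0$, for which $\Gamma(t_0,y_0)\le\log(4^n\cR_\mu\cR_\nu)\le\Delta_1$. For $j=1,\dots,J$, apply Proposition~\ref{prop:fields} at $t_j$, starting from $y_{j-1}$. Its hypothesis holds because $\Gamma$ is nondecreasing in $t$. Except with probability $20J/L^2\le1/100$, we obtain fields with $\Gamma(t_j,y_j)\le\Delta_{j+1}$ for all $j\le J$.

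For part (a) of the theorem, use the first procedure when $k_j\le\sqrt n$ and the second otherwise. This costs $\tO(n^{5/2})$ steps. For part (b), always use the first procedure, which costs $\tO(n^3)$ steps.

\emph{The last field.} Set $t=t_*$, so that $k=1/100$. Start from $x=y_J$, whose surplus is at most $L^2$. Compute the estimates of Lemma~\ref{lem:heavy}. Stop if $\sum_u\hat a_u\le0.4$. Otherwise replace $x$ by $x+d$ and repeat.

If we do not stop, then $\E D\ge1/3$ and $H\ge2/3-0.23\ge1/3$. By \eqref{eq:descent} with $v=0$, the update lowers $\Phi$ by at least $1/90$. So we stop after at most $90L^2$ updates and $\tO(n^{5/2})$ expected steps. The final field $y_*$ has $\E D\le1/2$. Hence
\[
p_*\coloneqq\pi_{t_*,y_*}(D=0)\ge\tfrac12,\qquad Z=p_*\,\e^{\Phi(t_*,y_*)}.
\]

\emph{Estimating $\Phi(t_*,y_*)$.} Join the points $(\log t_0,y_0),\dots,(\log t_J,y_J),(\log t_*,y_*)$ by straight segments. On the segment that starts at index $j$, convexity gives $0\le\Gamma\le\Delta_j$. The penalty there is $\Omega(t_j)$, so $\Lambda=\tO(n^2/k_j)$. Take a fresh sample at the start of the segment, and apply Lemma~\ref{lem:integrate} with $\delta\coloneqq\eps/(100(J+2))$. The cost is
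\[
\tO\Bigl(n^{5/2}+\frac{n^2}{k_j}\cdot\frac{k_j}{\eps^2}\Bigr)=\tO\Bigl(n^{5/2}+\frac{n^2}{\eps^2}\Bigr).
\]

It remains to estimate $\Phi(1,0)$. Let $X^\circ$ be the state formed by the two given sets. Apply Lemma~\ref{lem:integrate} to the weights $w(X)\e^{\theta F(X)}$, where $F(X)\coloneqq-nL^2|X\setminus X^\circ|$. These weights are log-concave, and their exchange chains with penalty $1$ have total rate $n$. We have $\phi(0)=\Phi(1,0)$, while $\phi(1)$ is within a negligible error of $\log w(X^\circ)$. The oscillation of $\phi$ is at most $nL^2$. So this costs $\tO(n^2/\eps^2)$ steps as well.

The $J+2$ estimates together have root-mean-square error at most $\eps/100$. With probability at least $99/100$, they give an estimate $\widehat\Phi$ within $\eps/5$ of $\Phi(t_*,y_*)$.

\emph{The output.} Let $\hat p$ be the fraction of time with $D=0$ on a fresh trajectory of length $5000/\eps^2$ at $(t_*,y_*)$. This costs $\tO(n^{5/2}+n^2/\eps^2)$ steps. By Fact~\ref{fact:mc}(b), we have $|\hat p-p_*|\le\eps/10$ with probability at least $99/100$. Return $\hat p\,\e^{\widehat\Phi}$. On the events above, it lies in $[(1-\eps)Z,(1+\eps)Z]$.

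Finally, return zero if the number of steps exceeds $100$ times our bound on its expectation, or if the search for $y_*$ exceeds $90L^2$ updates. By Markov's inequality this adds at most $1/100$ to the failure probability, which remains below $1/4$. If $Z=0$, no state has $D=0$, and the output is always zero.
\end{proof}

\section{Proof of the Query Lower Bound}

We reduce from Gap-Hamming. Alice and Bob hold strings $\alpha,\beta\in\{0,1\}^N$, whose Hamming distance is either at most $N/2-\sqrt N$ or at least $N/2+\sqrt N$. Chakrabarti and Regev \cite{CR12} proved that any public-coin protocol that decides which case holds, with error at most $1/3$, communicates $\Omega(N)$ bits.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We may assume that $\eps$ is at most a small constant $\eps_0$. For $\eps_0<\eps\le1/2$, take the direct sum of a constant number $r$ of copies of an instance on $\lfloor n/r\rfloor$ elements, padded with loops. Then take the $r$th root of the estimate. A rank query to the direct sum costs $r$ queries to the instance.

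\emph{Parameters.} For even $q$ with $4\le q\le n$, put
\[
Q\coloneqq\binom q{q/2},\quad p\coloneqq\lfloor Q/q\rfloor,\quad m\coloneqq\lfloor n/q\rfloor,\quad N\coloneqq mp,\quad\sigma\coloneqq\sqrt N/Q.
\]
We have $\sigma\le\sqrt m\,2^{-q/2}$, and increasing $q$ by $2$ lowers $\sigma$ by at most a constant factor. Moreover $\sigma\ge20\eps$ when $q=4$, and $\sigma<20\eps$ when $q\ge n-1$. Choose the largest $q$ with $\sigma\ge20\eps$. Then $q=O(\log(n/\eps))$ and $\sigma=O(\eps)$. For small $\eps_0$ we have $\sigma\le1/100$. Since $Q\le2qN/m$,
\begin{equation}\label{eq:N}
N\ge\frac{m^2}{4q^2\sigma^2}=\Omega\left(\frac{n^2}{q^4\eps^2}\right).
\end{equation}

\emph{The matroids.} As in \cite{GS80}, sort the $q/2$-subsets of $\{1,\dots,q\}$ by their sums modulo $q$. Some class contains $p$ sets $F_1,\dots,F_p$, and no two of these differ by a single exchange. Removing any subfamily of them from the family of all $q/2$-subsets leaves the bases of a sparse paving matroid \cite{Oxl11}.

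With public randomness, the players apply a uniform permutation to the $N$ coordinates. They split the result into $m$ blocks of length $p$. For the $i$th block, Alice takes the matroid obtained by removing each $F_j$ with $\alpha_{ij}=1$. Her matroid $\cM$ is the direct sum of these $m$ matroids, padded with loops to $n$ elements. Bob builds $\cN$ from $\beta$ in the same way. The number of common bases is
\[
Z=\prod_{i=1}^m(Q-u_i),\qquad u_i\coloneqq|\{j:\alpha_{ij}=1\text{ or }\beta_{ij}=1\}|.
\]

\emph{The count reveals the distance.} Put $u\coloneqq\sum_iu_i=\frac12(|\alpha|+|\beta|+\operatorname{dist}(\alpha,\beta))$, and define $f(z)\coloneqq m\log(Q-z/m)$. Since $u_i\le Q/4$, Taylor expansion around $u/m$ gives
\[
|\log Z-f(u)|\le Q^{-2}\sum_i(u_i-u/m)^2.
\]
Each $u_i$ is hypergeometric, with mean $u/m$ and variance at most $p/4$. So the right side has expectation at most $\sigma^2/4$. With probability at least $19/20$, it is at most $5\sigma^2\le\sigma/20$.

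Let $u_0\coloneqq\frac12(|\alpha|+|\beta|+N/2)$. In the two cases of the promise, $u\le u_0-\sqrt N/2$ or $u\ge u_0+\sqrt N/2$. Since $f'\le-1/Q$, we have $f(u)\ge f(u_0)+\sigma/2$ or $f(u)\le f(u_0)-\sigma/2$, respectively. An estimate of $Z$ with relative error $\eps$ gives $\log Z$ within $2\eps\le\sigma/10$. Comparing its logarithm with $f(u_0)$ therefore decides the promise, with error at most $1/4+1/20<1/3$.

\emph{The protocol.} The players exchange $|\alpha|$ and $|\beta|$, and both simulate the counting algorithm with public randomness. Both know each query. The owner of the queried matroid sends its answer in $\lceil\log_2(n+1)\rceil$ bits. An algorithm with $T$ queries thus gives a protocol with $O(T\log n+\log N)$ bits. Hence $T=\Omega(N/\log n)$, and \eqref{eq:N} completes the proof.
\end{proof}

\end{document}
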